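\documentclass[10pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm,enumerate,hyperref}
\numberwithin{equation}{section}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\di}{div}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ric}{Ric}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\kk}{\Bbbk}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\scO}{\mathcal O}
\newcommand{\X}{\mathcal X}
\newcommand{\cL}{\mathcal L}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cT}{\mathcal T}
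\newcommand{\mfa}{\mathfrak a}
\newcommand{\mfb}{\mathfrak b}
\newcommand{\mfg}{\mathfrak g}
\renewcommand{\epsilon}{\varepsilon}

\title{A restriction theorem for K-stability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be an arbitrary K-semistable Fano variety, with $-K_X\sim_\Q rL$ for a globally generated line bundle $L$. We prove that a general member of $|dL|$ is divisorially stable once $d\geq 100\sqrt r$. This is a counterpart for varieties of the restriction theorems of Mehta--Ramanathan and Flenner.

We first show that a cyclic cover of $X$ of fixed order, branched over a general member of $|dL|$, is stable once $d$ exceeds a constant multiple of $\log r$. The proof differentiates an optimal destabilising valuation with respect to the coefficients of the equation.
\end{abstract}

\maketitle

\section{Introduction}

A theory of stability needs constructions which turn known stable objects into new ones. For sheaves, the basic construction is restriction: by Mehta--Ramanathan and Flenner \cite{MR,Fle}, a semistable sheaf remains semistable on a general hypersurface of large degree. For varieties, the most widely used construction is the passage to a branched cover \cite{AGP,Der,LZ}. Dervan--Papazachariou \cite{DP} extended it to Boucksom--Jonsson's divisorial stability \cite{BoJ}, showing that a semistable variety has equivariantly stable cyclic covers when the branch divisor has sufficiently large degree.

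Suppose that $X$ is a Fano variety with $-K_X\sim_\Q rL$, and that $D\in|dL|$. When $d\geq r$, the pair $(X,D)$ is log Calabi--Yau or of log general type. The stability of $D$ is then automatic \cite{Oda}, and the stability of the covers follows by interpolation \cite{Der}. When $d<r$, the divisor is itself Fano and neither argument applies. The purpose of this paper is to show that stability is nevertheless inherited by a \emph{general} divisor, in degrees far below $r$.

Throughout the introduction, $X$ is a complex klt Fano variety of dimension $n\geq2$, and $L$ is an ample, globally generated line bundle with $-K_X\sim_\Q rL$. We recall that $r\leq n+1$, and that K-stability and divisorial stability agree for Fano varieties.

\begin{theorem}\label{main}
Suppose that $X$ is K-semistable and $d\geq100\sqrt r$. Then $(Y,L|_Y)$ is divisorially stable for a general $Y\in|dL|$.
\end{theorem}

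Some bound on $d$ is needed, as a general hyperplane section of the Grassmannian $\mathrm{Gr}(2,5)$ is K-unstable \cite{Fuj17}.

The main step concerns pairs, and does not require $X$ to be semistable. We write $\delta_L$ for the stability threshold taken with respect to $L$, so that $(X,cD)$ is K-semistable exactly when $\delta_L(X,cD)\geq r-cd$. With $\log$ the natural logarithm, set
$$q(r)=\lceil\max\{20,3\log r\}\rceil.$$

\begin{theorem}\label{pairs}
Let $c\in(0,1)$ be rational, and let $q\geq\max\{q(r),(1-c)^{-1}\}$ be an integer. Suppose that $d\geq64q$ and $cd<r$. Then for a general $D\in|dL|$, either $(X,cD)$ is K-stable or
$$\delta_L(X,cD)>\delta_L(X)-64cq.$$
In particular $(X,cD)$ is K-stable provided $\delta_L(X)\geq r-c(d-64q)$.
\end{theorem}

The condition $\delta_L(X)>r-cd$ is clearly necessary for K-stability of $(X,cD)$. Thus for fixed $c$, the criterion is sharp up to an error of order $\log r$.

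\begin{corollary}\label{covers}
Let $m\geq2$ divide $d$, and put $c=1-1/m$ and $q=\max\{q(r),m\}$. Suppose that $d\geq64q$, that $cd<r$, and that $\delta_L(X)\geq r-c(d-64q)$; the last condition holds whenever $X$ is K-semistable. Then the $m$-fold cyclic cover of $X$ branched over a general member of $|dL|$ is K-stable.
\end{corollary}

To prove Theorem \ref{pairs}, we take a valuation optimally destabilising the generic pair and differentiate in the coefficients of the equation of $D$. The leading terms of these derivations are vector fields on the associated degeneration of $X$. If $D$ has large multiplicity along the valuation, there are very many of them. On the other hand, optimality bounds the slope of the sheaf they generate, and positivity of the tangent sheaf then bounds their number. The two estimates are incompatible.

Differentiating a destabilising object on a generic section is the idea behind the theorems of Grauert--M\"ulich and Flenner \cite{Fle}, and differentiation in parameter directions is also central to \cite{EKL}. We rely on the theory of optimal degenerations of Blum--Liu--Zhou and Liu--Xu--Zhuang \cite{BLZ,LXZ}, and on a slope inequality of Druel--Guenancia--P\u aun \cite{DGP}.

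Earlier results in the range $d<r$ use either special geometry or the stability of the divisor. For $X=\mathbb P^n$, Theorem \ref{main} is known for all $d\geq3$ through Fermat hypersurfaces \cite{Tia,AGP}. Liu--Zhu \cite{LZ} and Campo--DeVleming--Duarte Guerreiro \cite{CDD} deduce the stability of a cover from that of its branch divisor, and the latter authors apply this to complete intersections. The method of Abban--Zhuang \cite{AZ} bounds the threshold of a variety in terms of that of a divisor, whereas we need a bound in the opposite direction. We obtain one by varying the coefficient $c$.

\begin{theorem}\label{threshold}
Let $t_0\leq\min\{\delta_L(X),r\}$ be rational and let $d\geq64q(r)$. Suppose that $t_1=t_0-d-136r/d$ exceeds $2d$. Then $\delta_L(D)\geq t_1$ for a general $D\in|dL|$.
\end{theorem}

For K-semistable $X$, this misses K-semistability of $D$ by $136r/d$. We recover the loss by degenerating a hypersurface to a cyclic cover, in the manner of Mori \cite{Mor}, and applying Corollary \ref{covers}. Iterating Theorem \ref{main} then produces K\"ahler--Einstein metrics.

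\begin{corollary}\label{metrics}
Suppose that $X$ is smooth and K-semistable. Then a general positive-dimensional complete intersection in $X$, all of whose degrees with respect to $L$ are at least $100\sqrt r$, admits a K\"ahler--Einstein metric.
\end{corollary}

We have not optimised the constants, and the results are of interest for large index. Theorem \ref{main} enters the range $d<r$ when $r>10^4$, and Corollary \ref{covers} does so when $r$ exceeds about $1400$. We do not know whether $\sqrt r$ and $\log r$ can be replaced by absolute constants.

\section{Divisorial stability of Fano varieties}

We work over $\C$, or over a field abstractly isomorphic to $\C$. Fano varieties are normal, projective and klt. Limits in $k$ are taken along sufficiently divisible integers.

\subsection{Valuative stability}

In the proof of Theorem \ref{main} we will meet a polarisation with one base point, so we use the following setting.

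\begin{definition}
Let $X$ be a Fano variety of dimension $n\geq2$, and let $L$ be an ample $\Q$-Cartier Weil divisor with $-K_X\sim_\Q rL$. We call $r$ the \emph{index}. We say that $(X,L)$ is \emph{admissible} if $r\leq n+1$, the base locus of $|L|$ is finite, and $|L|$ defines a generically finite map.
\end{definition}

If $L$ is Cartier and globally generated, then $(X,L)$ is admissible. Indeed, by Kawamata--Viehweg vanishing the polynomial $\chi(kL)$ vanishes at the integers $-r<k<0$, so $r\leq n+1$. We prove Theorem \ref{pairs} and Corollary \ref{covers} for all admissible $(X,L)$ such that $dL$ is Cartier and globally generated.

Write $R_k=H^0(X,kL)$, $R=\bigoplus_kR_k$ and $N_k=\dim R_k$. For a divisorial valuation $v$, let $S_k(v)$ be the maximum of $\frac1{kN_k}\sum_iv(\sigma_i)$ over all bases $(\sigma_i)$ of $R_k$. The maximum is attained by any basis compatible with the filtration defined by $v$, and $S_k(v)$ converges to a limit $S(v)$ \cite{BlJ}. For $D\in|dL|$ with $(X,cD)$ klt, set
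$$\delta_L(X,cD)=\inf_v\frac{A_X(v)-c\,v(D)}{S(v)},$$
where $A_X$ is the log discrepancy. When $cd<r$, the pair is K-semistable if and only if $\delta_L(X,cD)\geq r-cd$. It is K-stable, or equivalently divisorially stable, if and only if the inequality is strict \cite{Fuj19,Li,LXZ,BoJ}.

\begin{lemma}\label{hsop}
If $g_0,\dots,g_n$ is a homogeneous system of parameters of $R$, then
$$S(v)\geq\frac1{n+1}\sum_i\frac{v(g_i)}{\deg g_i}.$$
\end{lemma}

\begin{proof}
Choose a free graded submodule of $R$ of maximal rank over the polynomial ring in the $g_i$. Its codimension in $R_k$ is $O(k^{n-1})$. On its monomial basis in degree $k$, the average exponent of $g_i$ is asymptotic to $k/((n+1)\deg g_i)$.
\end{proof}

We compute log discrepancies with differential forms. For a rational top form $\Omega$ and a valuation $w=b\ord_E$, put $a_w(\Omega)=b(\ord_E\Omega+1)$; for the trivial valuation put $a_w(\Omega)=0$. We treat an $\ell$-canonical form as the $\ell$-th power of a formal top form. Then
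$$A_X(w)=a_w(\Omega)-w(\di\Omega),$$
and $a_w\geq0$ on any top form which is a product of forms $dg/g$. If $w$ is the Gauss extension to $\Phi(y)$ of a valuation $w'$ on $\Phi$, meaning that $w(\sum\phi_iy^i)=\min_i(w'(\phi_i)+iw(y))$, then
\begin{equation}\label{gauss}
a_w(\Omega'\wedge dy)=a_{w'}(\Omega')+w(y).
\end{equation}

\subsection{Families and optimal degenerations}

We use two foundational results.

\begin{theorem}\cite{BL,BLX}\label{open}
In a $\Q$-Gorenstein family of log Fano pairs $(X,cD)$ as above, over a normal base, the function $\min\{\delta_L(X,cD),r-cd\}$ of the geometric fibres is constructible and lower semicontinuous. The locus of K-stable geometric fibres is open.
\end{theorem}

\begin{theorem}\cite[Theorem 1.2]{LXZ}, \cite[Theorem 1.1]{BLZ}\label{optimal}
Suppose that $t=\delta_L(X,cD)\leq r-cd$. Then some prime divisor over $X$ computes $t$. Every such divisor induces a special test configuration, whose central fibre $(X_0,cD_0)$ is a log Fano pair satisfying $\delta_{L_0}(X_0,cD_0)=t$ for the induced polarisation $L_0$.
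\end{theorem}

\subsection{Slopes}

We normalise the degree of a torsion-free sheaf by $\deg\cF=c_1(\cF).L^{n-1}/L^n$, and denote slopes by $\mu$. Thus the tangent sheaf $\cT_X$ has slope $r/n$. The following is essentially due to Druel--Guenancia--P\u aun; see also Hisamoto--Iwai \cite{HI}.

\begin{proposition}\label{tangent}
If $0<t\leq\min\{\delta_L(X),r\}$, then $\mu_{\min}(\cT_X)\geq t/n$.
\end{proposition}

\begin{proof}
Take a rational $\gamma\in(0,1)$ with $(1-\gamma)r<t$. By \cite{BL} there is an effective $\Theta\sim_\Q-K_X$ such that $(X,\gamma\Theta)$ is a uniformly K-stable log Fano pair. Its Ding functional is coercive \cite{LTW}. Replacing $\Theta$ by a K\"ahler form $\theta\in c_1(X)$ lowers this functional by at most a constant, so by \cite{BBEGZ} there is a solution of $\Ric\omega=(1-\gamma)\omega+\gamma\theta$ with bounded potentials.

It is shown in \cite[Section 2.2]{DGP} that the existence of such a solution implies
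$$\mu(\cF)\leq\bigl(1+\gamma(n/p-1)\bigr)\mu(\cT_X)$$
for every subsheaf $\cF\subset\cT_X$ of rank $p$. (The computation there is for a fixed $\gamma$, and does not use that $\gamma$ is small.) Hence $\deg(\cT_X/\cF)\geq(n-p)(1-\gamma)r/n$. Now let $(1-\gamma)r$ tend to $t$.
\end{proof}

We need two estimates for spaces of sections. In both proofs, $C$ is a general complete intersection curve of $n-1$ members of $|\ell L|$, with $\ell$ large and divisible. It lies in the locus where $X$ is smooth and the sheaves concerned are locally free, and restriction to $C$ preserves their Harder--Narasimhan filtrations \cite{Fle}. The first estimate is a Wronskian argument.

\begin{lemma}\label{wronskian}
Suppose that $\mu_{\min}(\cT_X)\geq t/n>0$. Let $\cG$ be torsion-free of rank $\rho$, with $\mu_{\max}(\cG)\leq qt/n$ for an integer $q\geq0$. Then
$$h^0(X,\cG)\leq(q+1)\rho\binom{n+q}q.$$
\end{lemma}

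\begin{proof}
Let $I_j$ be the image of $H^0(X,\cG)\otimes\scO_C$ in the restriction to $C$ of the bundle of $j$-jets of $\cG$, and put $I_{-1}=0$. The kernel of $I_j\to I_{j-1}$ is a subsheaf of $(\Sym^j\Omega^1_X\otimes\cG)|_C$. If its rank is $\nu_j$, then its normalised degree is at most $\nu_j(q-j)t/n$.

For large $j$, the sheaf $I_j$ is trivial of rank $\nu=h^0(X,\cG)$. Summing degrees gives $\sum_jj\nu_j\leq q\nu$, and therefore $\sum_{j\leq q}\nu_j\geq\nu/(q+1)$. The last sum is at most $\rho\binom{n+q}q$.
\end{proof}

The second is an asymptotic form of the Le Potier--Simpson estimate \cite{Sim}.

\begin{lemma}\label{simpson}
Let $\cF$ be semistable of rank $p$ and slope $\mu\geq0$, and let $J=\alpha k$ with $\alpha>0$ rational. Then
$$\dim\Hom(\Sym^J\cF,\scO(kL))\leq\binom{J+p-1}{p-1}N_k\bigl(\exp(-n\alpha\mu)+o(1)\bigr).$$
\end{lemma}

\begin{proof}
Filter by the order of vanishing along $C$. The $j$-th graded piece embeds in $\binom{j+n-2}{n-2}$ copies of the space of sections on $C$ of $\Sym^J\cF^*\otimes\scO((k-j\ell)L)$. This bundle on $C$ is semistable, of unnormalised slope $\ell^{n-1}L^n(k-j\ell-J\mu)$. It has no sections if the slope is negative. Otherwise its space of sections has dimension at most its rank times one more than its slope. Summing over $j$ gives the stated bound, with $\max\{1-\alpha\mu,0\}^n\leq\exp(-n\alpha\mu)$ in place of the exponential.
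\end{proof}

\section{Stability along a general divisor}

In this section $(X,L)$ is admissible, $dL$ is Cartier and globally generated, and $c\in(0,1)$ is rational with $cd<r$.

\subsection{The generic divisor}\label{setup}

Let $s_0,\dots,s_N$ be a basis of the complex vector space $V=H^0(X,dL)$. Let $\kk$ be an algebraic closure of $\C(a_0,\dots,a_N)$, which as a field is isomorphic to $\C$. We extend scalars to $\kk$, without changing the notation for $X$ and $R_k$; this does not change $\delta_L(X)$. The \emph{generic divisor} $D$ is the divisor of $f=\sum a_is_i$. It avoids the base locus of $|L|$, and $(X,D)$ is log canonical by Bertini's theorem.

Assume that $t=\delta_L(X,cD)\leq r-cd$, and let $v=\ord_E$ compute $t$. Put
$$A=A_X(v),\qquad S=S(v),\qquad\tau=v(D),\qquad\lambda=\tau/S.$$
Then $\tau\leq A$ and $A-c\tau=tS$. Testing with $v$ shows that
\begin{equation}\label{interpolate}
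\delta_L(X,c'D)\leq t+(c-c')\lambda\qquad\text{for }0\leq c'\leq c.
\end{equation}
Our task is to bound $\lambda$, so we assume from now on that $\tau>0$.

The centre of $v$ lies in $D$, so there is a section $x_0$ of $L$, defined over $\C$, with $v(x_0)=0$. We identify $\sigma\in R_k$ with the element $\sigma/x_0^k$ of $F=\kk(X)$. This is compatible with $v$, and gives inclusions $R_k\subset R_{k+1}$. After a complex change of basis, $s_0=x_0^d$ is the function $1$.

Let $\X\to\Spec\kk[T]$ be the test configuration of Theorem \ref{optimal}. The valuation $\ord_{X_0}$ is the Gauss extension of $v$ to $F(T)$ with value $1$ on $T$. Let $\cL$ be the closure in $\X$ of $\di(x_0)\times\Gm$, so that
$$H^0(\X,k\cL)=\bigoplus_{j\in\mathbb Z}T^{-j}\{\sigma\in R_k:v(\sigma)\geq j\}.$$
Since $X_0$ is a normal Cartier divisor, $\X$ is regular at its codimension one points. Hence $L_0=\cL|_{X_0}$ is a Weil divisor.

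The \emph{initial form} of $g\in F^*$ is the restriction of $T^{-v(g)}g$ to $X_0$. It is an element of $F_0=\kk(X_0)$, homogeneous of weight $v(g)$ for the $\Gm$-action. For $k$ sufficiently divisible, $R_{0,k}=H^0(X_0,kL_0)$ is spanned by the initial forms of elements of $R_k$. In particular all weights of the spaces $R_{0,k}$ are nonnegative. The divisor $D_0$ is defined by the initial form $f_0\in R_{0,d}$ of $f$, which has weight $\tau$. Let $v_0$ be the valuation on $F_0$ given by the lowest weight. Then $S(v_0)=S$.

Choose a pluricanonical form $\Omega$ on $X$ with divisor $-r\di(x_0)$, so that $a_v(\Omega)=A$. The residue of $T^{-A}\Omega\wedge dT/T$ along $X_0$ is a pluricanonical form $\Omega_0$ with divisor $-rL_0$, homogeneous of weight $A$. Thus $A_{X_0}(w)=a_w(\Omega_0)$ for each divisorial valuation $w$ centred outside $L_0$, and in particular $A_{X_0}(v_0)=A$.

\subsection{Vector fields on the central fibre}

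For $s=\sum b_is_i\in V\otimes\kk=R_d$, let $\partial_s$ be the derivation $\sum b_i\,\partial/\partial a_i$ of $\kk$. Extend it to $F$ so that it vanishes on $\C(X)$. It preserves each $R_k$, and
$$\partial_sf=s.$$
The $\partial_s$ exhaust the $\C$-derivations of $\kk$, so they are closed under brackets.

\begin{definition}
The \emph{drop} of a $\C$-derivation $\partial$ of $F$ is $\epsilon(\partial)=\sup_{g\in F^*}\,(v(g)-v(\partial g))$.
\end{definition}

The drop is never $+\infty$. Indeed, spread $E$ out over a variety \'etale over an open subset of $V$. Then $\partial$ becomes a rational vector field, and its drop is its order of pole along $E$ as a section of the logarithmic tangent bundle. This order is unchanged by further \'etale base change.

Suppose that $\epsilon(\partial_s)\leq e$, for an integer $e\geq1$. Then $T^e\partial_s$ preserves the spaces $H^0(\X,k\cL)$, and hence the sheaves $\scO_\X(k\cL)$. Its restriction to $X_0$ is $\kk$-linear, because $e\geq1$. We thus obtain a vector field $\eta$ on $X_0$ of weight $-e$, which preserves each $\scO(kL_0)$. It is nonzero exactly when $\epsilon(\partial_s)=e$, in which case we call it the \emph{leading term} of $\partial_s$. It is nilpotent on each $R_{0,k}$, so it generates an additive group action preserving $L_0$.

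Let $\mfg_e$ be the space of vector fields obtained in this way, and set
$$\mfg=\bigoplus_{e>\tau/2}\mfg_e.$$
This is a finite-dimensional, graded, nilpotent Lie algebra. Since $R_{0,d}$ has no negative weights,
\begin{equation}\label{linear}
\eta\eta'f_0=0\qquad\text{for all }\eta,\eta'\in\mfg.
\end{equation}

\begin{lemma}\label{many}
Let $1\leq h\leq d$ be an integer with $\lambda\geq8h$. Then $\dim\mfg\geq\binom{p-1+h}h$ for some integer $p\geq(3n-1)/4$.
\end{lemma}

\begin{proof}
The dimension of $\mfg$ is the codimension in $R_d$ of $\{s:\epsilon(\partial_s)\leq\tau/2\}$. As $\partial_sf=s$, this subspace is contained in $\{s:v(s)\geq\tau/2\}$.

Choose sections $x_1,\dots,x_n$ of $L$ with finitely many common zeros, and a section $z$ of $dL$ vanishing at none of these. Let $P=\kk[x_1,\dots,x_n]\subset R$. Let $I\subset P$ be the ideal generated by the forms $g$ of degree $h$ with $v(g)\geq\tau/2$, and let $p$ be the Krull dimension of $P/I$. Since $P_h\subset R_d$, Noether normalisation gives
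$$\dim\mfg\geq\dim P_h/I_h\geq\binom{p-1+h}h.$$
Now $n-p$ general elements of $I_h$, together with $p$ general elements of $P_1$ and $z$, form a system of parameters of $R$. By Lemma \ref{hsop} we have $S\geq(n-p)\tau/(2h(n+1))$, so $n-p\leq(n+1)/4$.
\end{proof}

\subsection{Slopes of sheaves of vector fields}

Fix a nonzero graded abelian subalgebra $\mfa\subset\mfg$. Let $\cG\subset\cT_{X_0}$ be the image of $\mfa\otimes\scO_{X_0}$, and let $\rho$ be its rank. We emphasise that we do not saturate $\cG$.

Choose homogeneous elements $\eta_1,\dots,\eta_\rho\in\mfa$ forming a basis of the generic fibre of $\cG$, with dual basis $\xi_1,\dots,\xi_\rho$. As $\mfa$ is abelian, the rational functions $\xi_i(\eta)$ are $\mfa$-invariant for all $\eta\in\mfa$.

Let $\cF\subset\cG$ be a subsheaf of rank $p\geq1$, invariant under $\Gm$ and $\exp(\mfa)$. After reordering the $\eta_i$, its generic fibre has a unique basis of the form
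$$\theta_i=\eta_i+\sum_{j>p}b_{ij}\eta_j,\qquad1\leq i\leq p.$$
By uniqueness, the $b_{ij}$ are $\mfa$-invariant and the $\theta_i$ are homogeneous. So the $\theta_i$ are commuting locally nilpotent derivations of the graded ring generated by the $R_{0,k}$ and the $b_{ij}$. Let $\Phi\subset F_0$ be their common kernel. The local slice construction \cite[Chapter 1]{Fre} gives homogeneous elements $y_1,\dots,y_p$, algebraically independent over $\Phi$, such that
$$F_0=\Phi(y_1,\dots,y_p),\qquad R_{0,k}\subset\Phi[y_1,\dots,y_p],\qquad\theta_i=\partial/\partial y_i.$$

Write $\deg_\cF$ for the total degree in the $y_i$. Let $M(\cF)$ be the limit of the average of $\deg_\cF/k$ over a basis of $R_{0,k}$ compatible with the degree filtration. Since $-\deg_\cF$ is a divisorial valuation, the limiting distribution of $\deg_\cF/k$ is that of an affine function on an Okounkov body \cite{LM}. In particular $M(\cF)$ exists. A half-space containing the barycentre of a convex body contains at least the fraction $\exp(-1)$ of its volume \cite{Gru}, so
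\begin{equation}\label{grunbaum}
\dim\{\sigma\in R_{0,k}:\deg_\cF\sigma<M(\cF)k\}\leq(1-\exp(-1)+o(1))N_k.
\end{equation}

Optimality of $v$ gives a lower bound for $M(\cF)$.

\begin{lemma}\label{order}
We have $(p-c)/t\leq M(\cF)\leq2/\lambda$.
\end{lemma}

\begin{proof}
Let $\sigma\in R_{0,k}$ be homogeneous, with $\deg_\cF\sigma=j$. Some product of $j$ of the $\eta_i$ does not annihilate $\sigma$, so $v_0(\sigma)\geq j\tau/2$. Averaging gives the upper bound.

The lowest weight term of an element of $\Phi$ lies in $\Phi$, so $v_0$ is a Gauss extension of $v_0|_\Phi$ in the variables $y_i$. For a small rational $\kappa>0$, let $v_\kappa$ be the Gauss extension of $v_0|_\Phi$ with $v_\kappa(y_i)=v_0(y_i)-\kappa$. On homogeneous elements of $R_{0,k}$ we have
$$v_\kappa=v_0-\kappa\deg_\cF\geq0.$$
Thus $v_\kappa$ is centred outside $L_0$, and $S(v_\kappa)=S-\kappa M(\cF)$. By \eqref{linear} we have $\deg_\cF f_0\leq1$, so $v_\kappa(D_0)\geq\tau-\kappa$.

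The unipotent group $\exp(\mfa)$ preserves the divisor of $\Omega_0$, and hence $\Omega_0$ itself. As the $b_{ij}$ are $\mfa$-invariant, the Lie derivatives of $\Omega_0$ along the $\theta_i$ also vanish. Therefore $\Omega_0=\Omega'\wedge dy_1\wedge\dots\wedge dy_p$ for a pluricanonical form $\Omega'$ on $\Phi$, and \eqref{gauss} gives $A_{X_0}(v_\kappa)=A-p\kappa$. Since $\delta_{L_0}(X_0,cD_0)=t$, we obtain
$$A-p\kappa-c(\tau-\kappa)\geq t(S-\kappa M(\cF)).$$
Subtracting $A-c\tau=tS$ proves the lower bound.
\end{proof}

We next convert this into an upper bound on slopes. The point is that sections of large degree in the $y_i$ can be differentiated many times, which produces many sections of $\Sym^J\cF^*\otimes\scO(kL_0)$.

\begin{proposition}\label{slope}
We have
$$\mu_{\max}(\cG)\leq\frac tn\max\left\{20,\ 3\log\rho,\ \frac1{1-c}\right\}.$$
\end{proposition}

\begin{proof}
Let $\cF$ be the maximal destabilising subsheaf of $\cG$, which is invariant by uniqueness. Let $p$ be its rank and $\mu$ its slope, and put $\zeta=n\mu/t$. We may assume that $\zeta>20$. Set $\alpha=(p-c)/t$ and $J=\alpha k$. Fix a rational $\beta\in[0,\alpha]$, and set $i=\beta k$.

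Let $\Gamma$ be the degeneracy divisor of $(\eta_1,\dots,\eta_\rho)\colon\scO^\rho\to\cG$. Its degree is $\deg\cG\leq\rho\mu$. It moves without fixed components, as $\cG$ is globally generated. By Cramer's rule, the poles of $\xi_l(\eta)$ are bounded by $\Gamma$ for all $\eta\in\mfa$. Put $U=H^0(X_0,kL_0-i\Gamma)\subset R_{0,k}$. Siu's inequality \cite[Theorem 2.2.15, Example 2.2.33]{Laz}, applied to the moving part of $|\Gamma|$ on a resolution, gives
\begin{equation}\label{siu}
\dim U\geq(1-n\beta\rho\mu-o(1))N_k.
\end{equation}

Let $\mathcal P$ be the space of forms of degree $i$ in $\xi_1,\dots,\xi_p$ with coefficients in $U$, and let $\nabla=\sum_{l\leq p}\xi_l\,\partial/\partial y_l$. We claim that $\nabla^{J-i}$ defines a linear map
\begin{equation}\label{nabla}
\mathcal P\longrightarrow\Hom(\Sym^J\cF,\scO(kL_0)).
\end{equation}
Indeed, for $P\in\mathcal P$ consider the form $(\sum_{l\leq\rho}\xi_l\eta_l)^{J-i}P$ of degree $J$ on the generic fibre of $\cG$, where the $\eta_l$ act on coefficients. Its value at $\eta\in\mfa$ is $\eta^{J-i}(P(\eta))$, because the $\xi_l(\eta)$ are invariant. This value lies in $R_{0,k}$, because $P(\eta)$ does. Since $\mfa$ generates $\cG$, the form defines a homomorphism $\Sym^J\cG\to\scO(kL_0)$. Its restriction to $\cF$ is $\nabla^{J-i}P$, by invariance of the $b_{lj}$. This proves the claim.

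The operators $\nabla$ and $\sum_ly_l\,\partial/\partial\xi_l$ generate an action of $\mathfrak{sl}_2$ on $\Phi[y_1,\dots,y_p,\xi_1,\dots,\xi_p]$. Hence $\nabla^{j-i}$ is injective on forms of bidegree $(j,i)$ whenever $j\geq i$. It follows that all coefficients of an element of the kernel of \eqref{nabla} satisfy $\deg_\cF<J$. By Lemma \ref{order} we have $J\leq M(\cF)k$. So \eqref{grunbaum} and \eqref{siu} show that \eqref{nabla} has rank at least
$$\binom{i+p-1}{p-1}N_k\bigl(\exp(-1)-n\beta\rho\mu-o(1)\bigr).$$
We compare this with Lemma \ref{simpson}, noting that $n\alpha\mu=(p-c)\zeta$.

If $p=1$, take $\beta=0$. We obtain $\exp(-1)\leq\exp(-(1-c)\zeta)$, so that $\zeta\leq(1-c)^{-1}$.

If $p\geq2$, take $\beta=1/(6n\rho\mu)$. Then $1\leq\alpha/\beta\leq6\rho^2\zeta$ and $\exp(-1)-1/6>1/5$. Therefore
$$1/5\leq(6\rho^2\zeta)^{p-1}\exp(-(p-1)\zeta),$$
which implies $\zeta\leq\log(30\rho^2\zeta)$. For $\zeta>20$ we have $\log(30\zeta)\leq\zeta/3$, and so $\zeta\leq3\log\rho$.
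\end{proof}

\subsection{Proof of the theorem on pairs}

We now play the lower and upper bounds against each other.

\begin{proposition}\label{key}
Let $q\geq\max\{q(r),(1-c)^{-1}\}$ be an integer, and suppose that $d\geq64q$. Then $\lambda<64q$.
\end{proposition}

\begin{proof}
Suppose that $\lambda\geq64q$. We first note that $r\geq32q$. If $c\geq1/2$, this follows from $r>cd$. If $c\leq1/2$, it follows from $rS\geq tS=A-c\tau\geq\tau/2$.

Put $h=8q$ and $x=(n+1)/h$, so that $x\geq4$. Set $B=3x/4+9/10$. The integer $p$ of Lemma \ref{many} satisfies $p-1\geq3(n+1)/4-2$, and hence
\begin{equation}\label{lower}
\dim\mfg\geq\left(\frac{p-1+h}h\right)^h\geq B^{8q}.
\end{equation}

Let $\mfa$ be a maximal graded abelian ideal of $\mfg$, and put $\nu=\dim\mfa$. This ideal is its own centraliser. Otherwise, by nilpotence, the image of the centraliser in $\mfg/\mfa$ would contain a nonzero homogeneous central element, which we could adjoin to $\mfa$. Thus $\mfg/\mfa$ acts faithfully on $\mfa$ by strictly triangular matrices, and
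$$\dim\mfg\leq\nu(\nu+1)/2\leq\nu^2.$$

Lemma \ref{order} with $\cF=\cG$ gives $\rho\leq2t/\lambda+1\leq r$. So $\mu_{\max}(\cG)\leq qt/n$ by Proposition \ref{slope}. Since $\delta_{L_0}(X_0)\geq t$, Proposition \ref{tangent} and Lemma \ref{wronskian} apply to $X_0$, and yield
$$\nu\leq(q+1)r\binom{n+q}q\leq(q+1)r\exp(q)(8x+1)^q.$$
As $q\geq q(r)$, we have $(q+1)^2\leq\exp(q/3)$ and $r^2\leq\exp(2q/3)$. Moreover $8x+1\leq11B$ and $\exp(3)<21$. Therefore
$$\dim\mfg\leq(2541B^2)^q.$$
Comparison with \eqref{lower} gives $B^6\leq2541$, whereas $B^6\geq3.9^6>3500$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{pairs}]
By Theorem \ref{open}, it is enough to treat the generic divisor. If $(X,cD)$ is not K-stable, then $t\leq r-cd$. Proposition \ref{key} and \eqref{interpolate} with $c'=0$ give $t>\delta_L(X)-64cq$. These two inequalities for $t$ are incompatible when $\delta_L(X)\geq r-c(d-64q)$.
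\end{proof}

\begin{proof}[Proof of Corollary \ref{covers}]
We return to the ground field $\C$, and take $f\in V$ general. The cover is $\pi\colon Y=\Proj R[y]/(y^m-f)\to X$, where $\deg y=d/m\geq2$, and it satisfies $K_Y=\pi^*(K_X+cD)$. The pair $(X,cD)$ is K-stable by Theorem \ref{pairs}. K-polystability lifts along crepant Galois covers of log Fano pairs \cite[Theorem 1.2]{LZ}, so $Y$ is K-polystable. It remains to show that $\Aut^0(Y)$ is trivial.

The class group of $Y$ is finitely generated, so $\Aut^0(Y)$ acts on $|\pi^*L|=\pi^*|L|$. The kernel of the action is finite, as this system defines a generically finite map. The Galois group acts trivially on the system. Hence the commutator of a Galois element with an element of $\Aut^0(Y)$ lies in the finite kernel, and is trivial by connectedness. Thus $\Aut^0(Y)$ maps with finite kernel to $\Aut(X,D)$, which is finite by K-stability \cite{BX}.
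\end{proof}

\section{Interpolation and hypersurface sections}

From now on, the polarisation $L$ of $X$ is Cartier and globally generated. Theorem \ref{pairs} covers coefficients up to about $1-64/d$. To reach the divisor itself, we must also control the remaining coefficients.

\subsection{Coefficients close to one}

We keep the notation of Section \ref{setup}, and write $\partial_0=\partial_{s_0}$, so that $\partial_0f=1$. We first show that when $\tau$ is close to $A$, all the $\partial_s$ are close to multiples of $\partial_0$.

\begin{lemma}\label{drop}
For $s\in V$, the derivation $\vartheta_s=\partial_s-s\partial_0$ has drop at most $A-\tau$.
\end{lemma}

\begin{proof}
We may assume that $s=s_1$. Fix $g\in F^*$ with $\vartheta_sg\neq0$, and a finite extension $K$ of $\C(a_0,\dots,a_N)$ over which $E$ and $g$ are defined. We view $v$ as a divisorial valuation of $K(X)$ over $\C$. For a nonzero rational $n$-form $\omega$ on the complex variety $X$,
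$$\omega\wedge\frac{df}f\wedge\frac{dg}g\wedge da_2\wedge\dots\wedge da_N=\frac{\vartheta_sg}{fg}\,\omega\wedge da_0\wedge\dots\wedge da_N.$$
The value of $a_v$ on the right-hand side is $v(\vartheta_sg/g)-\tau+A+v(\di\omega)$.

On a log resolution of the complex variety $X$, near the centre of $v$, write $\omega=\phi\,du_1/u_1\wedge\dots\wedge du_n/u_n$, where the coordinates include equations for the exceptional divisors. Since $X$ is klt, $v(\phi)\geq v(\di\omega)$. As the $a_i$ are units for $v$, the value of $a_v$ on the left-hand side is at least $v(\di\omega)$. Thus $v(\vartheta_sg/g)\geq\tau-A$.
\end{proof}

\begin{proposition}\label{dichotomy}
Suppose that $t>2d$. Then $\lambda\leq2t$ or $t\geq(1-c)d(n+1)$.
\end{proposition}

\begin{proof}
Suppose that $\lambda>2t$. Put $e=\epsilon(\partial_0)\geq\tau$ and $\Delta=e-\lfloor A-\tau\rfloor$. Since $A-\tau\leq tS$,
\begin{equation}\label{depth}
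\Delta\geq\tau-tS>tS>2dS.
\end{equation}
By Lemma \ref{drop}, we have $\epsilon(\partial_s)\leq e$ for all $s\in V$. Let $\eta\in\mfg$ be the leading term of $\partial_0$. We claim that $\eta$ maps $\scO(kL_0)$ into $\scO((k-d)L_0)$ for every $k$.

Suppose that this fails at the generic point of a prime divisor $G\subset X_0$. The local ring $\scO$ of $\X$ at this point is regular of dimension two. Let $u\in\scO$ be an equation for $\cL$. By assumption there is a $\sigma\in u^{-k}\scO$ such that the element
$$\psi=u^kT^e\partial_0\sigma\in\scO$$
does not lie in $(u^d,T)$. Let $\mfb\subset\scO$ be the ideal generated by the $u^ds$ for $s\in V$. It contains a power of $T$, since $V$ is base point free. We have
$$u^ds\,\psi=u^d\bigl(u^kT^e\partial_s\sigma\bigr)-u^{d+k}T^e\vartheta_s\sigma.$$
The first term on the right lies in $u^d\scO$. The second therefore lies in $\scO$, and it is divisible by $T^\Delta$ by Lemma \ref{drop}. Hence $\mfb\psi\subset(u^d,T^\Delta)$. On the other hand $T^{\Delta-1}\psi\notin(u^d,T^\Delta)$, as $T$ is a prime element not dividing $u$. We conclude that $T^{\Delta-1}\notin\mfb$.

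By Skoda's theorem in dimension two \cite[Section 9.6]{Laz}, the multiplier ideal of $\mfb^2$ is contained in $\mfb$. So there is a divisorial valuation $w$ centred on $\Spec\scO$ with
\begin{equation}\label{skoda}
A_\X(w)+(\Delta-1)w(T)\leq2w(\mfb).
\end{equation}
In particular $w(\mfb)>0$, and hence $w(T)>0$.

Now let $l$ be large and divisible, and let $(\sigma_i)$ be a basis of $R_l$ compatible with $v$. Consider
$$\Gamma_l=\frac1{lN_l}\sum_i\bigl(\di(T^{-v(\sigma_i)}\sigma_i)+l\cL\bigr).$$
The initial forms of the $\sigma_i$ are a basis of $R_{0,l}$, so the coefficient of $G$ in $\Gamma_l|_{X_0}$ is at most $S_l(\ord_G)$. This converges to $S(\ord_G)\leq1/t<1/(2d)$. By inversion of adjunction, $(\X,X_0+2d\Gamma_l)$ is log canonical at the generic point of $G$. Thus
$$A_\X(w)\geq w(T)+2d\,w(\Gamma_l).$$
Choose $s\in V$ not vanishing at the centre of $w$ on $X$. Then $w(\sigma_i)\geq(l/d)w(s)$, so $w(u^l\sigma_i)\geq(l/d)w(\mfb)$. Hence $w(\Gamma_l)\geq w(\mfb)/d-S_l(v)w(T)$. Letting $l\to\infty$ gives
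$$A_\X(w)\geq2w(\mfb)+(1-2dS)w(T).$$
Together with \eqref{skoda}, this gives $\Delta\leq2dS$, contradicting \eqref{depth}. The claim is proved.

Take $\mfa=\kk\eta$ and $\cF=\cG$. The kernel of $\eta^j$ on $R_{0,k}$ is $\{\deg_\cF<j\}$, and by the claim its image lies in $R_{0,k-jd}$. Summing the codimensions of these kernels over $j\geq1$, we find
$$M(\cF)\leq\int_0^{1/d}(1-xd)^n\,\mathrm dx=\frac1{d(n+1)}.$$
Lemma \ref{order} now gives $t\geq(1-c)d(n+1)$.
\end{proof}

\subsection{The threshold of a general hypersurface}

\begin{proof}[Proof of Theorem \ref{threshold}]
The hypotheses imply $d<r$ and $t_1<r-d$. By Theorem \ref{open}, we may take $D$ to be the generic divisor. The function $t(c)=\delta_L(X,cD)$ is positive, nonincreasing and concave on $[0,1)$, and hence continuous on $(0,1)$.

Put $q=\lfloor d/64\rfloor\geq q(r)$ and $c_1=1-1/q$. By Theorem \ref{pairs}, $t(c_1)\geq t_0-d$. Define
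$$t_*=\frac{t_0-d}{1+2/q},\qquad c_*=1-\frac{t_*}{d(n+1)}\in(0,1).$$
Since $q\geq20$, we have $2/q\leq135/d$, and so $t_*\geq t_0-d-135r/d\geq t_1+1$.

We claim that $t(c_*)\geq t_*$. If not, then $c_1<c_*$, and by continuity there is a rational $c\in(c_1,c_*]$ with $2d<t(c)<t_*$. For this $c$ we have $t(c)<r-cd$ and $t(c)<(1-c)d(n+1)$. Proposition \ref{dichotomy} shows that $\lambda\leq2t(c)$. But then \eqref{interpolate} gives
$$t(c_1)\leq t(c)(1+2/q)<t_0-d,$$
which is a contradiction.

We have $S(\ord_D)=1/(d(n+1))$. So $\ord_D$ computes $t(c_*)$, and $t(c_*)=t_*<r-c_*d$. The associated central fibre is the cone $X_0=\Proj(R/(f))[y]$, where $\deg y=d$ and $D_0=\{y=0\}$. Here $R/(f)$ is the section ring of $D$, by vanishing. By Theorem \ref{optimal}, $\delta_{L_0}(X_0,c_*D_0)=t_*$.

The complement of the vertex in $X_0$ is a line bundle over $D$. The pullback to it of a divisorial valuation $u$ on $D$ has log discrepancy $A_D(u)$, and has value zero on $D_0$. Decomposing sections according to powers of $y$ shows that its $S$-invariant is $\frac n{n+1}S(u)$. Therefore
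$$\delta_L(D)\geq\frac n{n+1}t_*\geq t_*-1\geq t_1.\qedhere$$
\end{proof}

\subsection{Proof of the main theorem}

If $d\geq r$, then a general $Y\in|dL|$ is klt with $K_Y\sim_\Q(d-r)L$, and such polarised varieties are divisorially stable \cite{Oda,BoJ}. So we assume that $100\sqrt r\leq d<r$, which forces $r>10^4$. Write
$$d=4a+b,\qquad a=\lfloor d/5\rfloor,\qquad a\leq b\leq a+4.$$
Then $a\geq19\sqrt r$, and consequently
\begin{equation}\label{numbers}
64q(r)\leq a,\qquad136r/a\leq0.38a,\qquad2r/b\leq0.01a.
\end{equation}

Choose general elements $h\in R_a$, $g\in R_b$ and $f\in R_d$. Put $R'=R/(h)$ and $R''=R/(h,g)$. These are the section rings of Fano varieties $X'\supset X''$, of indices $r-a$ and $r'=r-a-b$. We apply Theorem \ref{threshold} twice, and obtain
$$\delta_L(X')\geq r-1.38a,\qquad\delta_L(X'')\geq t'':=r'-0.76a.$$
Its hypotheses hold by \eqref{numbers}, since $r>4a+b$ gives $r-1.38a>2a$ and $t''>2.24a>2b$.

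The degree $d$ need not have any suitable divisor. We therefore degenerate to a cover of an auxiliary variety $Z$, birational to $X'$. With $\deg z=4a$ and $\deg w=b$, set
$$Z=\Proj R'[z]/(zg-f),\qquad W=\Proj R''[z,w]/(zw-f).$$
We continue to write $L$ for the class of $\scO(1)$.

\begin{lemma}\label{auxiliary}
The pair $(Z,L)$ is admissible of index $r'$, and $\delta_L(Z)\geq r'-a$.
\end{lemma}

\begin{proof}
We begin with $W$. Its affine cone is Cohen--Macaulay. The loci $z\neq0$ and $w\neq0$ in the cone are isomorphic to $\Spec R''\times\Gm$, and they cover it in codimension one. So the cone is normal. If $\Omega''$ generates a pluricanonical module of $R''$, then $\Omega''\wedge dz/z$ generates one of the cone.

Let $\Gm$ act on $(z,w)$ with weights $(1,-1)$. An invariant divisorial valuation $u$ centred on the cone is a Gauss extension, in the variable $z$, of its restriction $u''$ to $R''$. This restriction is nontrivial, since $u(z),u(w)\geq0$ have sum $u''(f)$. By \eqref{gauss}, the valuations $u$ and $u''$ have the same log discrepancy. Taking an equivariant resolution, we see that the cone is klt. As $\scO(1)$ is invertible outside two points, $W$ is a Fano variety of index $r'$.

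Now let $u$ be an invariant divisorial valuation on $W$, evaluated on sections. On $R''_k$ it has the form $\gamma k+u'$, where $\gamma\geq0$ and $u'$ is a divisorial or trivial valuation on $X''$. By the previous paragraph,
$$A_W(u)=\gamma r'+A_{X''}(u')\geq t''(\gamma+S(u')).$$
Since $d\leq2r'$ and $(X'',\di f)$ is log canonical, we also have
$$u(z)+u(w)=\gamma d+u'(f)\leq2A_W(u).$$
The weight decomposition of $H^0(W,kL)$ is
$$\bigoplus_{j\geq0}z^jR''_{k-4aj}\ \oplus\ \bigoplus_{j>0}w^jR''_{k-bj}.$$
As $\dim X''=n-2$, the average of $j/k$ tends to $1/(4an)$ in the first sum and to $1/(bn)$ in the second. Hence
$$S(u)\leq\gamma+S(u')+\frac{u(z)+u(w)}{bn}\leq A_W(u)\left(\frac1{t''}+\frac2{bn}\right).$$
Using $t''\leq\min\{n,r\}$ and \eqref{numbers}, we obtain $A_W(u)/S(u)\geq t''-2r/b\geq r'-a$. The threshold of a K-unstable Fano variety is the infimum of this ratio over invariant divisors \cite[Theorem 1.2]{Zhu}. So $\delta_L(W)\geq r'-a$, whether or not $W$ is K-semistable.

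Finally, the rings $R'[z,w]/(g-\epsilon w,zw-f)$, for $\epsilon\in\C$, form a flat family of complete intersections in $\Spec R'[z,w]$. They define $W$ when $\epsilon=0$, and $Z$ otherwise. By adjunction and inversion of adjunction, this is a $\Q$-Gorenstein family of Fano varieties of index $r'$. Theorem \ref{open} gives $\delta_L(Z)\geq r'-a$. We have $r'\leq n-1=\dim Z$. The system $|L|$ on $Z$ has a single base point, and it defines a generically finite map because $Z\dashrightarrow X'$ is birational.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
On $Z$ the divisor $4aL$ is Cartier and globally generated, and $H^0(Z,4aL)=\C z\oplus R'_{4a}$. A general member of $|4aL|$ is therefore $\{z=s\}$, for some $s\in R_{4a}$. By Lemma \ref{auxiliary} and \eqref{numbers},
$$\delta_L(Z)\geq r'-a\geq r'-\tfrac34\bigl(4a-64q(r')\bigr).$$
Also $\frac34\cdot4a<r'$. So Corollary \ref{covers} applies to $Z$ with $m=4$, and shows that
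$$Y_0=\Proj R[y]/\bigl(h,\ (y^4+s)g-f\bigr),\qquad\deg y=a,$$
is a K-stable Fano variety.

Consider the flat family of complete intersections
$$Y_\epsilon=\Proj R[y]/\bigl(h-\epsilon y,\ (y^4+s)g-f\bigr).$$
Near $\epsilon=0$ this is a $\Q$-Gorenstein family of Fano varieties, so its general fibre is K-stable by Theorem \ref{open}. For $\epsilon\neq0$ we may eliminate $y$, which identifies $Y_\epsilon$ with the member $\{(\epsilon^{-4}h^4+s)g=f\}$ of $|dL|$ on $X$. Thus $|dL|$ has a K-stable member. By Theorem \ref{open} again, its general member is K-stable, and hence divisorially stable.
\end{proof}

\begin{proof}[Proof of Corollary \ref{metrics}]
A general complete intersection is smooth. If it is not Fano, then its first Chern class is zero or negative, and the theorems of Aubin and Yau apply. If it is Fano, then so are the intermediate intersections, and their indices are at most $r$. Applying Theorem \ref{main} to one equation at a time, and then Theorem \ref{open}, shows that a general complete intersection is K-stable. It therefore admits a K\"ahler--Einstein metric \cite{CDS}.
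\end{proof}

\begin{thebibliography}{BBEGZ19}

\bibitem[AZ22]{AZ} H. Abban and Z. Zhuang, \emph{K-stability of Fano varieties via admissible flags}, Forum Math. Pi 10 (2022).

\bibitem[AGP06]{AGP} C. Arezzo, A. Ghigi and G. P. Pirola, \emph{Symmetries, quotients and K\"ahler--Einstein metrics}, J. Reine Angew. Math. 591 (2006).

\bibitem[BBEGZ19]{BBEGZ} R. Berman, S. Boucksom, P. Eyssidieux, V. Guedj and A. Zeriahi, \emph{K\"ahler--Einstein metrics and the K\"ahler--Ricci flow on log Fano varieties}, J. Reine Angew. Math. 751 (2019).

\bibitem[BlJ20]{BlJ} H. Blum and M. Jonsson, \emph{Thresholds, valuations, and K-stability}, Adv. Math. 365 (2020).

\bibitem[BL22]{BL} H. Blum and Y. Liu, \emph{Openness of uniform K-stability in families of $\Q$-Fano varieties}, Ann. Sci. \'Ec. Norm. Sup\'er. 55 (2022).

\bibitem[BLX22]{BLX} H. Blum, Y. Liu and C. Xu, \emph{Openness of K-semistability for Fano varieties}, Duke Math. J. 171 (2022).

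\bibitem[BLZ22]{BLZ} H. Blum, Y. Liu and C. Zhou, \emph{Optimal destabilization of K-unstable Fano varieties via stability thresholds}, Geom. Topol. 26 (2022).

\bibitem[BX19]{BX} H. Blum and C. Xu, \emph{Uniqueness of K-polystable degenerations of Fano varieties}, Ann. of Math. 190 (2019).

\bibitem[BoJ23]{BoJ} S. Boucksom and M. Jonsson, \emph{A non-Archimedean approach to K-stability, II: divisorial stability and openness}, J. Reine Angew. Math. 805 (2023).

\bibitem[CDD26]{CDD} L. Campo, K. DeVleming and T. Duarte Guerreiro, \emph{K-stability of complete intersections}, arXiv:2608.09293.

\bibitem[CDS15]{CDS} X. Chen, S. Donaldson and S. Sun, \emph{K\"ahler--Einstein metrics on Fano manifolds, I--III}, J. Amer. Math. Soc. 28 (2015).

\bibitem[Der16]{Der} R. Dervan, \emph{On K-stability of finite covers}, Bull. Lond. Math. Soc. 48 (2016).

\bibitem[DP23]{DP} R. Dervan and T. S. Papazachariou, \emph{On divisorial stability of finite covers}, arXiv:2306.07151.

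\bibitem[DGP24]{DGP} S. Druel, H. Guenancia and M. P\u aun, \emph{A decomposition theorem for $\Q$-Fano K\"ahler--Einstein varieties}, C. R. Math. Acad. Sci. Paris 362 (2024); arXiv:2008.05352.

\bibitem[EKL95]{EKL} L. Ein, O. K\"uchle and R. Lazarsfeld, \emph{Local positivity of ample line bundles}, J. Differential Geom. 42 (1995).

\bibitem[Fle84]{Fle} H. Flenner, \emph{Restrictions of semistable bundles on projective varieties}, Comment. Math. Helv. 59 (1984).

\bibitem[Fre17]{Fre} G. Freudenburg, \emph{Algebraic theory of locally nilpotent derivations}, second edition, Springer, 2017.

\bibitem[Fuj17]{Fuj17} K. Fujita, \emph{Examples of K-unstable Fano manifolds with the Picard number 1}, Proc. Edinb. Math. Soc. 60 (2017).

\bibitem[Fuj19]{Fuj19} K. Fujita, \emph{A valuative criterion for uniform K-stability of $\Q$-Fano varieties}, J. Reine Angew. Math. 751 (2019).

\bibitem[Gr\"u60]{Gru} B. Gr\"unbaum, \emph{Partitions of mass-distributions and of convex bodies by hyperplanes}, Pacific J. Math. 10 (1960).

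\bibitem[HI26]{HI} T. Hisamoto and M. Iwai, \emph{The Miyaoka--Yau inequality and the delta invariant for Fano varieties I: klt Fano case}, arXiv:2607.25181.

\bibitem[Laz04]{Laz} R. Lazarsfeld, \emph{Positivity in algebraic geometry I, II}, Springer, 2004.

\bibitem[LM09]{LM} R. Lazarsfeld and M. Musta\c t\u a, \emph{Convex bodies associated to linear series}, Ann. Sci. \'Ec. Norm. Sup\'er. 42 (2009).

\bibitem[Li17]{Li} C. Li, \emph{K-semistability is equivariant volume minimization}, Duke Math. J. 166 (2017).

\bibitem[LTW22]{LTW} C. Li, G. Tian and F. Wang, \emph{The uniform version of Yau--Tian--Donaldson conjecture for singular Fano varieties}, Peking Math. J. 5 (2022).

\bibitem[LXZ22]{LXZ} Y. Liu, C. Xu and Z. Zhuang, \emph{Finite generation for valuations computing stability thresholds and applications to K-stability}, Ann. of Math. 196 (2022).

\bibitem[LZ22]{LZ} Y. Liu and Z. Zhu, \emph{Equivariant K-stability under finite group action}, Internat. J. Math. 33 (2022).

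\bibitem[MR82]{MR} V. B. Mehta and A. Ramanathan, \emph{Semistable sheaves on projective varieties and their restriction to curves}, Math. Ann. 258 (1982).

\bibitem[Mor75]{Mor} S. Mori, \emph{On a generalization of complete intersections}, J. Math. Kyoto Univ. 15 (1975).

\bibitem[Oda12]{Oda} Y. Odaka, \emph{The Calabi conjecture and K-stability}, Int. Math. Res. Not. (2012).

\bibitem[Sim94]{Sim} C. Simpson, \emph{Moduli of representations of the fundamental group of a smooth projective variety I}, Publ. Math. IH\'ES 79 (1994).

\bibitem[Tia00]{Tia} G. Tian, \emph{Canonical metrics in K\"ahler geometry}, Birkh\"auser, 2000.

\bibitem[Zhu21]{Zhu} Z. Zhuang, \emph{Equivariant K-stability and optimal destabilization}, Invent. Math. 226 (2021).

\end{thebibliography}

\end{document}
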